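\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem*{covering}{Covering Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\CC}{\mathcal{C}(3)}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\UU}{\mathcal{U}}
\newcommand{\YY}{\mathcal{Y}}
\newcommand{\om}{\omega}
\newcommand{\eps}{\epsilon}
\newcommand{\sm}{\smallsetminus}
\newcommand{\bd}{\partial}
\newcommand{\ov}{\overline}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\area}{\operatorname{area}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diam}{\operatorname{diam}}
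\newcommand{\Mod}{\operatorname{mod}}

\begin{document}

\title[Typical cubic polynomials]{Almost every cubic polynomial is hyperbolic or infinitely renormalizable}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that Lebesgue almost every complex cubic polynomial is either hyperbolic or infinitely renormalizable. This was known for quadratic and unicritical polynomials. The essential case is that of two critical points which accumulate on each other. The parapuzzle pieces then have complex dimension two and obey no Koebe distortion theorem. In its place we prove an area theorem, which bounds the volume of a parapuzzle piece by the volume near certain real tori in it.
\end{abstract}

\maketitle
\tableofcontents

\section{The general picture}

This paper asks how much volume non-hyperbolic maps can occupy in the space of cubic polynomials. The model is the Mandelbrot set. By cutting its limbs into parapuzzle pieces, Yoccoz proved rigidity of the non-hyperbolic parameters that are at most finitely renormalizable \cite{Hu}. Shishikura showed that these parameters have zero area \cite{Sh}; the counterpart for Julia sets is due to Lyubich and Shishikura. Thus almost every quadratic polynomial is hyperbolic or infinitely renormalizable. Avila, Lyubich and Shen extended this to the families $z^d+c$ \cite{ALS}.

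The cubic connectedness locus $\CC\subset\C^2$ is connected \cite{BH} but not locally connected \cite{La}. Petersen and Zakeri \cite{PZ} recently found a family of limbs in it, the lemon limbs, and parametrized the main renormalization locus of each. They proposed to continue the quadratic program by studying puzzles and parapuzzles in these limbs \cite[\S2, Problem 6]{PZ}. The cubic analogue of Yoccoz's rigidity theorem is available from the work of Kozlovski and van Strien \cite{KvS}. Here we prove the analogue of Shishikura's theorem. To our knowledge it is the first result of this kind for a full family of complex polynomials with two independent critical points.

In one parameter, a parapuzzle piece is a quasiconformal copy of a puzzle piece, so area estimates pass from the dynamical plane to the parameter plane. When two critical points accumulate on each other, neither can be held fixed while the other moves. A parapuzzle piece then resembles a product of two puzzle pieces, but injective holomorphic maps of $\C^2$ can distort volume arbitrarily. A large hole in the dynamical plane may therefore correspond to a negligible set of parameters.

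What survives in two variables is the maximum principle: volume can concentrate near the boundary of a piece but not in its middle. We arrange the argument so that nothing more is needed.

\section{Statement of results}

A cubic is \emph{hyperbolic} if each critical orbit tends to $\infty$ or to an attracting cycle. It is \emph{infinitely renormalizable} if it has renormalizations (polynomial-like restrictions of iterates, with connected Julia set) of arbitrarily large period.

\begin{thmx}[Typical cubics]\label{A}
Lebesgue almost every complex cubic polynomial is either hyperbolic or infinitely renormalizable.
\end{thmx}

In particular, the volume of $\CC$ and of each lemon limb is carried by maps of these two kinds. The bifurcation locus of the cubic family can have positive volume only if the set of infinitely renormalizable cubics does.

Let $\YY$ be the set of non-hyperbolic cubics that are at most finitely renormalizable, have no indifferent cycle, and satisfy no critical orbit relation. The last two conditions remove only a countable union of proper real-analytic sets, so Theorem \ref{A} says that $\YY$ is null. Call $P\in\YY$ \emph{interlocked} if the orbit of each critical point accumulates on the other critical point.

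\begin{thmx}[Definite probability of escape]\label{B}
For every interlocked $P\in\YY$ there are a constant $c>0$ and parapuzzle pieces $\PP_n$ shrinking to $P$ such that
$$\vol(\PP_n\sm\CC)\ge c\,\vol(\PP_n).$$
\end{thmx}

The proof is organized as follows.

\begin{itemize}
\item In \S\ref{sec:trans}--\S\ref{sec:coord} we set up the parapuzzle. We show that the positions of the two critical values give holomorphic coordinates wherever the relevant moduli are large.
\item In \S\ref{sec:wide} we show that once these moduli are large, at least half of the parameters lie outside $\CC$. The idea that moduli grow for typical parameters is taken from \cite{ALS}.
\item In \S\ref{sec:area} we prove the area theorem. It shows that merely definite moduli become large with definite probability. This is the main new step.
\item In \S\ref{sec:bounds} we obtain definite moduli throughout a parapuzzle piece from the Covering Lemma of Kahn and Lyubich \cite{KL}, following \cite{AKLS,KvS,QY}. This proves Theorem \ref{B}.
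\item In \S\ref{sec:A} we deduce Theorem \ref{A}. Cubics that are not interlocked reduce to one-parameter arguments of Yoccoz and McMullen.
\end{itemize}

\medskip\noindent\textbf{Some open problems.}
\begin{enumerate}
\item We prove nothing about the measure of the infinitely renormalizable cubics. Is it zero?
\item Extend Theorem \ref{A} to degrees $\ge4$. Our area theorem uses the fact that the faces of a parapuzzle piece are foliated by disks. In higher degree the leaves are no longer curves.
\end{enumerate}

\section{Notation and transversality}\label{sec:trans}

We use the following conventions.

\begin{itemize}
\item Cubics are written $P(z)=z^3-3a^2z+b$ with $a\ne0$; this differs from the normal form of \cite{PZ} by a translation. The critical points are $\om_1,\om_2$. The critical values $v_1,v_2$ are distinct and serve as local coordinates in parameter space, with
$$\bd_iP(z):=\frac{\bd P}{\bd v_i}(z)=\frac{P'(z)}{P''(\om_i)(z-\om_i)}.$$
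We write $\vol$ for Lebesgue measure in these coordinates.
\item An \emph{expanding set} is a compact forward invariant set on which $|(P^n)'|\ge2$ for some $n$. It has zero area and moves holomorphically under perturbation.
\item For Jordan domains $B\Subset A$, $\Mod(A,B)$ is the modulus of $A\sm\ov B$.
\end{itemize}

If $f:A'\to A$ is proper of degree $\le D$ and $f(B')\subset B$, then
\begin{equation}\label{eq:mod}
\Mod(A',B')\ge\Mod(A,B)/D.
\end{equation}
A lower bound $m$ for $\Mod(A,B)$ gives upper bounds for the hyperbolic diameter of $B$ in $A$ and for $\diam B/\dist(B,\bd A)$. Both are $O(e^{-2\pi m})$ as $m\to\infty$.

For $0\le\kappa\le1$ put
$$L_{ji}(\kappa)=\sum_{n\ge0}\kappa^n\,\frac{\bd_iP(P^n(\om_j))}{(P^n)'(v_j)}.$$
The series converges if the orbit of $v_j$ avoids the critical points and either escapes or lies in an expanding set. In that case the point $v_j$ has a dynamical continuation $z(P)$, given by the B\"ottcher coordinate or by expansion. Differentiating along its orbit shows that the row $L_j(1)$ is the differential of $v_j-z$.

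The next lemma for $\kappa=1$ is Levin's \cite{Le}. The use of $\kappa$ as a homotopy parameter is in the spirit of \cite{LSS}.

\begin{lemma}\label{lem:trans}
Suppose $P$ has no indifferent cycle. The rows $L_j(\kappa)$ belonging to critical values with the above property are linearly independent.
\end{lemma}

\begin{proof}
Let $T\varphi(z)=\sum_{P(y)=z}\varphi(y)/P'(y)^2$. For non-critical $x$ the residue theorem gives
$$T\Big(\frac1{z-x}\Big)=\frac1{P'(x)}\Big(\frac1{z-P(x)}-\sum_i\frac{\bd_iP(x)}{z-v_i}\Big).$$
Hence
$$q_j(z)=\sum_{n\ge0}\frac{\kappa^n}{(P^n)'(v_j)\,(z-P^n(v_j))}\qquad\text{satisfies}\qquad q_j-\kappa Tq_j=\sum_i\frac{L_{ji}(\kappa)}{z-v_i}.$$
Suppose $\sum\lambda_jL_j(\kappa)=0$ and set $q=\sum\lambda_jq_j$. Then $q=\kappa Tq$, so $\int_E|q|\le\int_{P^{-1}E}|q|$ for every bounded Borel set $E$. Taking large disks shows that $q$ vanishes near $\infty$. So $|q|\,dA$ is a finite measure, and is therefore invariant. It gives no mass to the attracting basins, whose union is dense. Since $q$ is holomorphic off a closed null set, $q=0$ almost everywhere. The measure $\nu=\bar\bd q/\pi$ satisfies $\nu=\sum\lambda_j\delta_{v_j}+\kappa P_*(\nu/P')$, so all $\lambda_j$ vanish.
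\end{proof}

\begin{corollary}\label{cor:exp}
The cubics with a critical value in an expanding set form a null set.
\end{corollary}

\begin{proof}
Discard the cubics with an indifferent cycle. By stability of expanding sets, the rest are covered by countably many sets $\{P:v_j\in h_P(H)\}$, where $h$ is the motion of an expanding set $H$ over a bidisk. By Lemma \ref{lem:trans}, each of them lies on a coordinate disk along which $v_j$ does not follow a single point of the motion. Over such a disk extend $h$ to the plane by S\l odkowski's theorem \cite{Sl}. The map $P\mapsto h_P^{-1}(v_j)$ is non-constant and locally quasiregular, so the preimage of $H$ has zero area. Now apply Fubini's theorem.
\end{proof}

\section{Puzzles and parapuzzles}\label{sec:puzzle}

\subsection{The initial puzzle}\label{ss:initial}

Fix $P_0\in\YY$. Let $k\in\{1,2\}$ be the number of its critical points in the Julia set $J$, and let $\om_1$ be one of them. If $k=2$, let $\Lambda$ be the whole parameter space. If $k=1$, the orbit of $\om_2$ tends to $\infty$ or to an attracting cycle. Then let $\Lambda$ be the local curve through $P_0$ on which the B\"ottcher coordinate of a high iterate of $\om_2$, respectively the multiplier of the cycle, is constant. Off a null set these curves form holomorphic foliations.

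We rely on the following results of \cite{KvS}; see also \cite{CDKS}.

\begin{itemize}
\item $P_0$ has a puzzle whose pieces shrink to points on $J$. Consequently every compact invariant subset of $J$ without critical points is expanding.
\item There is an arbitrarily small union $V_0$ of $k$ puzzle pieces $V_0^j\ni\om_j$, with disjoint closures, such that $P_0^n(\bd V_0)\cap\ov{V_0}=\emptyset$ for $n\ge1$. The $V_0^j$ are Jordan domains bounded by arcs in attracting basins and finitely many \emph{vertices}, which map to repelling cycles. For $k=2$ the arcs lie on external rays and equipotentials.
\item If the first return map to such a set is non-renormalizable, then its pieces shrink to points and it carries no invariant line field. Any combinatorial equivalence with another such map that is quasiconformal at the initial level is realized by a quasiconformal conjugacy.
\end{itemize}

For an open set $V$, let $K(V)$ be the set of points whose orbits never enter $V$. The components of $\C\sm K(V)$ are the \emph{landing domains} of $V$. The components of $V\sm P^{-1}(K(V))$ are its \emph{return domains}.

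Near the attracting cycles, $\infty$ included, the maps in $\Lambda$ are conformally conjugate in a way that respects the attracted critical orbit. Pulling back and using the $\lambda$-lemma, we obtain a holomorphic motion $h$ of $K(V_0)$ that commutes with the dynamics. It is defined near the closure of a small ball $\UU\subset\Lambda$ about $P_0$. We denote a moving point or set by the same letter at all parameters.

\subsection{Nice sets and boxes}

Let $P\in\UU$. A \emph{piece} of depth $n$ is a component of $P^{-n}(V_0)$. Two distinct pieces are disjoint, or one is compactly contained in the other. A \emph{nice set} is a union $V$ of pieces $V^j$ with $\om_j\in V^j\subset V_0^j$ $(j\le k)$ such that $\bd V\subset K(V)$. We write
$$Q^j=P(V^j).$$
Each landing domain of $V$ maps conformally onto some $V^j$. A \emph{$V$-piece} is a piece whose boundary lies in $K(V)$.

The \emph{parapuzzle piece} $\PP(V)$ is the largest connected open subset of $\UU$ containing $P$ over which $h$ extends to a holomorphic motion of $K(V)$ commuting with the dynamics. There is no monodromy: $K(V)$ is connected and contains no $\om_j$ with $j\le k$, so the extension is unique at each parameter. Clearly $\tilde V\subset V$ implies $\PP(\tilde V)\subset\PP(V)$. For $V$-pieces $Y_j\subset Q^j$ we define the \emph{box}
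$$\BB(Y)=\{P\in\PP(V):v_j\in Y_j\text{ for all }j\le k\}.$$

\begin{lemma}\label{lem:para}
Let $V$ be a nice set.
\begin{enumerate}
\item[(i)] $K(V)$ consists of an expanding set and of points attracted to the attracting cycles inherited from $P_0$, $\infty$ included. For every $V$-piece $Y$ the set $K(V)\cap\ov Y$ is connected.
\item[(ii)] Each component of $\BB(Y)$ is the parapuzzle piece of the nice set $\bigcup_jV^j\cap P^{-1}(Y_j)$.
\item[(iii)] If $P_n\in\PP(V)$ converge to a point of $\UU\sm\PP(V)$, then $\min_j\dist(v_j,\bd Q^j)\to0$.
\item[(iv)] If $Y\subsetneq Y'$ are $V$-pieces, then $\dist(Y,\bd Y')$ is bounded below on $\PP(V)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The first assertion is standard: it holds for $V_0$, and pieces deeper than $V$ pull back univalently along orbits in $K(V)$. The set $K(V)\cap\ov Y$ is a closed disk with disjoint open disks removed.

(ii) As long as $v_j\in Y_j$, no orbit avoiding the smaller nice set meets $\om_j$. So the motion lifts repeatedly and extends by the $\lambda$-lemma. Conversely, if the motion exists, a double cover of $\bd Y_j$ persists, and this forces $v_j\in Y_j$.

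(iii) We first show that $V$ is reached from $V_0$ by finitely many refinements of type (ii). Let $\hat V\supsetneq V$ be nice. Among the indices with $\hat V^j\ne V^j$ take one for which $\hat V^j$ has least depth, and let $Z$ be the largest piece with $\om_j\in Z\subsetneq\hat V^j$. We claim that $P(Z)$ is a $\hat V$-piece. Otherwise $P^r(Z)\subsetneq\hat V^i$ for some $r\ge1$ and some $i$, and maximality of $Z$ gives $P^r(\hat V^j)=\hat V^i$. Then $\hat V^i=V^i$ by the choice of $j$, contradicting the niceness of $V$.

At some refinement in this chain, the limit of $P_n$ belongs to the old parapuzzle piece but not to the new one. So in the limit $v_j\in\bd Y_j$ for some $j$, and $Q^j\subset Y_j$.

(iv) A fixed iterate maps $\bd Y'$ into $P(\bd V_0)$ and $Y$ into a landing domain of $V_0$. These two sets have disjoint closures and move over $\ov\UU$.
\end{proof}

Call $P\in\YY\cap\UU$ \emph{admissible} if each $\om_j$ with $j\le k$ lies in $J$ and accumulates on a critical point, and the first return map to $V_0$ is non-renormalizable.

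\begin{lemma}\label{lem:shrink}
If $P$ is admissible, then $\PP(V)$ shrinks to $P$ as the components of $V$ shrink to the critical points.
\end{lemma}

\begin{proof}
A map that lies in every $\PP(V)$ is combinatorially equivalent to $P$, by a correspondence that is conformal on the Fatou set. By the results quoted in \S\ref{ss:initial} it equals $P$. By Lemma \ref{lem:para}(iii) and (iv), each $\PP(V)$ contains the closure in $\UU$ of a deeper one. Since these sets are connected, they shrink to $P$.
\end{proof}

\section{Coordinates on parapuzzle pieces}\label{sec:coord}

In \S\ref{sec:coord}--\S\ref{sec:bounds} we assume $k=2$ and consider only nice sets with $\PP(V)\Subset\UU$. By Lemma \ref{lem:para}(i) and Corollary \ref{cor:exp},
\begin{equation}\label{eq:esc}
\text{almost every $P\in\PP(V)$ with a critical value in $K(V)$ lies outside $\CC$.}
\end{equation}

\begin{lemma}[Corners]\label{lem:corner}
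Let $z_j\in K(V)\cap Q^j$. The equations $v_1=z_1$, $v_2=z_2$ have at most one solution $P(z_1,z_2)$ in $\PP(V)$. The Jacobian determinant of $(v_1-z_1,v_2-z_2)$ at this solution is non-zero, and it has a continuous logarithm as a function of $(z_1,z_2)$.
\end{lemma}

We call $P(z_1,z_2)$ a \emph{corner}.

\begin{proof}
At a solution each critical orbit escapes or lies in an expanding set. So all cycles are repelling and the filled Julia set has zero area. Given two solutions, extend the motion between them to a quasiconformal homeomorphism of the plane, applying S\l odkowski's theorem along a chain of disks. This map is a conjugacy on $K(V)$, which contains the postcritical set, so it can be lifted indefinitely. The lifts converge to a quasiconformal conjugacy that is conformal on the basin of $\infty$. It is therefore affine, and the two solutions coincide.

The determinant equals $\det L(1)$. By Lemma \ref{lem:trans}, $\det L(\kappa)\ne0$ for $0\le\kappa\le1$. It is continuous in $(\kappa,z_1,z_2)$, because expansion on $K(V)$ is locally uniform, and it equals $1$ at $\kappa=0$.
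\end{proof}

\begin{lemma}[Charts]\label{lem:chart}
Let $Y_j\subset Q^j$ be $V$-pieces, equality being allowed. Let $a_j\ne b_j$ be points of $K(V)\cap Y_j$, with $a_j$ in the closure of a $V$-piece strictly inside $Q^j$. Suppose that
$$2R\,|b_j-a_j|\le\dist(a_j,\bd Y_j)\qquad\text{throughout }\BB(Y).$$
Put $w_j=(v_j-a_j)/(b_j-a_j)$. Then $w=(w_1,w_2)$ maps $\{P\in\BB(Y):|w_1|,|w_2|<R\}$, if non-empty, biholomorphically onto the bidisk of radius $R$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:para}(iii) and (iv) the map is proper. By Lemma \ref{lem:corner} the fiber over $0$ is a single simple point.
\end{proof}

\section{Wide parapuzzle pieces}\label{sec:wide}

\begin{definition}
A nice set $V$ is \emph{$m$-wide} if $\Mod(Q^j,U)\ge m$ throughout $\PP(V)$, for $j=1,2$ and every landing domain $U\subset Q^j$ of $V$.
\end{definition}

The goal of this section is the following.

\begin{theorem}\label{thm:wide}
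There is an absolute constant $m_*$ such that every $m_*$-wide nice set $W$ satisfies $\vol(\PP(W)\cap\CC)\le\frac12\vol(\PP(W))$.
\end{theorem}

\subsection{Estimates without distortion control}

A subset $E$ of a Jordan domain is \emph{$(L,\theta)$-thick} if every point of the domain is within hyperbolic distance $L$ of the center of a hyperbolic $\theta$-ball contained in $E$. Here $\theta\le1\le L$. Part (ii) of the next lemma is a crude quantitative form of a theorem of Luecking \cite{Lu}.

\begin{lemma}\label{lem:berg}
Let $f$ be holomorphic on a Jordan domain $\Omega$, with $\int_\Omega|f|^2=1$.
\begin{enumerate}
\item[(i)] The integral of $|f|^2$ over a hyperbolic ball of radius $r$ is at most $Cr^2$.
\item[(ii)] If $E$ is $(L,\theta)$-thick, then $\int_E|f|^2\ge\exp(-e^{CL})$ with $C=C(\theta)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Both statements are conformally invariant, as statements about the form $f\,dz$. For (i), take $\Omega$ to be the unit disk, center the ball at $0$, and use the mean value inequality.

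For (ii), cover $\Omega$ by unit balls $B_i$ with bounded overlap. The concentric balls $B_i^*$ of radius $L+3$ overlap at most $e^{CL}$ times. So the $B_i$ with $\int_{B_i^*}|f|^2\le2e^{CL}\int_{B_i}|f|^2$ carry at least half of the integral. Center such a $B_i$ at $0$ in the unit disk, and let $B'\subset E$ be a $\theta$-ball with center within distance $L$. In the ball of radius $L+2$, the ball $\frac12B'$ has harmonic measure at least $e^{-CL}$ as seen from $B_i$. The two-constants theorem and the mean value inequality give $\int_{B'}|f|^2\ge\exp(-e^{CL})\int_{B_i}|f|^2$, with a larger $C$. Now sum over $i$.
\end{proof}

\begin{lemma}\label{lem:transfer}
There is an absolute constant $m_0$ with the following property. Let $\BB=\BB(Y)$ be a box such that $\Mod(Q^j,Y_j)\ge m_0$ throughout $\PP(V)$ for $j=1,2$.
\begin{enumerate}
\item[(i)] Let $z(P)\in Y_1\sm K(V)$ be holomorphic on $\PP(V)$. The parameters for which $v_1$ is within hyperbolic distance $r$ of $z$ in $Y_1$ occupy a fraction at most $C\sqrt r$ of $\BB$.
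\item[(ii)] Let $E\subset Y_1\cap K(V)$ be $(L,\theta)$-thick throughout $\BB$. The parameters with $v_1\in E$ occupy a fraction at least $\exp(-e^{C(\theta)L})$ of $\BB$.
\end{enumerate}
The same holds with the indices exchanged.
\end{lemma}

\begin{proof}
Lemma \ref{lem:chart} applies in $\PP(V)$ to any points $a_j\ne b_j$ of $\bd Y_j$, with a radius $R$ that tends to $\infty$ with $m_0$. Fix $P_*\in\BB$ and choose $a_j,b_j$ realizing $\diam Y_j$ at $P_*$. Given any $P\in\BB$, replace $b_j$ by the point of $\bd Y_j$ farthest from $a_j$ at $P$. In the resulting chart $P$ lies in the closed unit bidisk, and the center is still $P(a_1,a_2)$. So $\BB$ has Kobayashi diameter $O(1/R)$ in $\PP(V)$. Within Kobayashi distance $O(1/R)$ of $P_*$, the motion extends to $(1+O(1/R))$-quasiconformal maps of the plane. These change the ratios $(x-z)/(y-z)$ by a uniformly small spherical distance. In particular $|w_1|<2$ on $\BB$.

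At $P_*$ cover $Y_2$ by disks $D(x_\alpha,\rho_\alpha/10)$, where $\rho_\alpha=\dist(x_\alpha,\bd Y_2)$, so that the disks $D(x_\alpha,\rho_\alpha/2)$ have bounded overlap. Choose $a_\alpha,b_\alpha\in\bd Y_2$ with $|x_\alpha-a_\alpha|=|b_\alpha-a_\alpha|=\rho_\alpha$. Put $w_2^\alpha=(v_2-a_\alpha)/(b_\alpha-a_\alpha)$, and let $\zeta_\alpha$ be the value of $(x_\alpha-a_\alpha)/(b_\alpha-a_\alpha)$ at $P_*$. The corner $P(a_1,a_\alpha)$ exists by Rouch\'e's theorem in the first chart, so $(w_1,w_2^\alpha)$ is a chart. By the preceding paragraph, the sets
$$S_\alpha=\{|w_1|<2,\ v_1\in Y_1,\ |w_2^\alpha-\zeta_\alpha|<1/4\}$$
lie in $\BB$ and cover it with bounded overlap. It suffices to prove the estimates in each $S_\alpha$.

Fix $w_2^\alpha$ and let $t=w_1$ vary in $|t|<R$. Extend the motion of $K(V)$, together with $z$ in case (i), to the plane over this disk. For $|t|<2$ the maps $h_t$ are $2$-quasiconformal. The map $t\mapsto h_t^{-1}(v_1)$ is a $2$-quasiconformal homeomorphism from the slice of $S_\alpha$ onto $Y_1$. Volume in the chart has density $|f|^2$, where the Jacobian $f$ is holomorphic. Now apply Lemma \ref{lem:berg} on each slice, using H\"older continuity of quasiconformal maps, and integrate over $w_2^\alpha$.
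\end{proof}

We take $m_0\ge4$ so large that $\Mod(A,B)\ge m_0$ also implies $2\diam B\le\dist(B,\bd A)$.

\subsection{Generations}

Suppose both critical points return to the nice set $V$. Let $V'$ be the union of the two critical return domains, and put $Q'^j=P(V'^j)$. A piece of \emph{generation} $g\ge0$ in $Q'^j$ is the pull-back of a component $V^i$, at the $(g+1)$-st visit to $V$, along an orbit whose first $g$ visits avoid $V'$. The only piece of generation $0$ is $Q'^j$ itself.

Such a piece $Y$ is a $V'$-piece and maps conformally onto $V^i$. It is the disjoint union of
\begin{itemize}
\item one landing domain of $V'$, the copy of $V'^i$;
\item pieces of generation $g+1$, the copies of the other return domains in $V^i$;
\item a set $E(Y)\subset K(V')$, the copy of $V^i\cap P^{-1}(K(V))$.
\end{itemize}
Every landing domain of $V'$ in $Q'^j$ arises in this way. Hence:
\begin{equation}\label{eq:wide}
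\text{if $\Mod(V^i,V'^i)\ge m$ on $\PP(V')$ for $i=1,2$, then $V'$ is $m$-wide.}
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:wide}]
Put $W_0=W$, $W_{n+1}=W_n'$ and $Q_n^j=P(W_n^j)$. By \eqref{eq:esc}, all the $W_n$ are defined for almost every $P\in\PP(W)\cap\CC$. So it suffices to prove the estimate in a single box $\BB_0$ formed by two landing domains of $W$, and we may assume $\BB_0$ meets $\CC$. We treat normalized volume on $\BB_0$ as a probability. Set
$$\mu_0=m_*,\qquad\mu_1=m_*/2,\qquad\mu_{n+2}=G_n=\lceil e^{\mu_{n+1}}\rceil.$$
Say that $P$ \emph{passes stage $n$} if it has passed the earlier stages and both critical values lie in pieces of generation $G_n$ for the pair $W_{n+1}\subset W_n$.

For parameters that have passed stages $0,\dots,n-1$, we claim that $\Mod(W_n^i,W_{n+1}^i)\ge\mu_{n+1}$ on $\PP(W_{n+1})$, so that $W_{n+1}$ is $\mu_{n+1}$-wide. For $n=0$ this follows from \eqref{eq:mod}. If $W_n$ is $\mu_n$-wide, its return domains have modulus at least $\mu_n/2$ in $W_n$. Passing stage $n$ then gives $\Mod(Q^j_{n+1},Q^j_{n+2})\ge G_n\mu_n/2\ge2\mu_{n+2}$. This is the inductive step.

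\smallskip\emph{Early landings are rare.} Apart from a null set, a parameter in $\CC$ can fail at stage $n$ in only one way. For some $g<G_n$ both critical values lie in pieces of generation $g$, and one of them lies in the copy of $W_{n+1}^i$. This copy has hyperbolic diameter $O(e^{-2\pi\mu_{n+1}})$ and contains a holomorphically moving preimage of $\om_i$. Apply Lemma \ref{lem:transfer}(i), with $V=W_n$ if $g=0$ and with $V=W_{n+1}$ if $g\ge1$. The probability of failing in this way at some stage is at most
$$C\sum_nG_ne^{-\pi\mu_{n+1}}.$$
This is less than $1/2$ if $m_*$ is large.

\smallskip\emph{Passing every stage has probability zero.} We first check that $K(W)$ is thick in $Q_0^j$. Work at a parameter in $\BB_0\cap\CC$. Since $W$ is wide, the forward orbit of $\bd Q_0^j$ stays at positive distance from $\ov W$. So $K(W)$ contains a neighborhood of every point of $\bd Q_0^j$ other than a vertex. At each vertex, linearization at the corresponding repelling cycle shows that $K(W)$ contains a self-similar sector around each of the two boundary rays. This gives $(L,\theta)$-thickness for some $L$ and $\theta$. Since $\BB_0\Subset\PP(W)$, we may use the same constants on all of $\BB_0$.

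A piece $Y$ of any generation for $W_{n+1}\subset W_n$ maps with degree $2$ onto some $Q_n^i$, and $E(Y)$ is the preimage of $K(W_n)$. The preimage of an $(L,\theta)$-thick set under a proper map of degree $2$ is $(L+C,\theta)$-thick. By induction, using generation $0$, all the sets $E(Y)$ at stage $n$ are $(L+C(n+1),\theta)$-thick.

By Lemma \ref{lem:transfer}(ii), in each box of generation $g\ge1$ a fraction at least $\eta_n=\exp(-e^{C'(n+1)})$ of the parameters does not reach generation $g+1$. Here $C'$ depends only on $\BB_0$. So stage $n$ is passed with probability at most $(1-\eta_n)^{G_n-1}$. This tends to $0$, because $G_n$ grows like a tower of exponentials.
\end{proof}

\section{An area theorem for parapuzzle pieces}\label{sec:area}

When the moduli are definite but not large, the charts of Lemma \ref{lem:chart} cover only a neighborhood of the corners. We now show that this neighborhood carries a definite share of the volume.

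\begin{definition}
A nice set $V$ is \emph{$D$-controlled} if for $j=1,2$ there are pieces $T_0\supset\dots\supset T_6$ (depending on $j$), whose landing domains are $V$-pieces, and an iterate $g_j:Q^j\to T_0$ of degree at most $D$, such that:
\begin{enumerate}
\item[(C1)] $g_j$ maps each landing domain of $V$ in $Q^j$ into a landing domain of $T_6$;
\item[(C2)] throughout $\PP(V)$, each landing domain of $T_{i+1}$ has modulus at least $m_0$ in the landing domain of $T_i$ that contains it.
\end{enumerate}
\end{definition}

\begin{theorem}\label{thm:control}
If $V$ is $D$-controlled, then $\vol(\PP(V)\sm\CC)\ge c(D)\vol(\PP(V))$ with $c(D)>0$.
\end{theorem}

The components of the $g_j$-preimages of the landing domains of $T_i$ will be called pieces of \emph{level} $i$. By (C1) their boundaries meet no landing domain of $V$, so they are $V$-pieces. The pieces of each level cover all landing domains of $V$ in $Q^j$. A piece of level $i+1$ has modulus at least $m_0/D$ in the piece of level $i$ around it.

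By \eqref{eq:esc} it suffices to prove the estimate in one non-empty box $\BB=\BB(Y_1,Y_2)$ of level $4$. Let $\hat Y_j$ and $Z_j$ be the pieces of levels $3$ and $1$ that contain $Y_j$. Let $\hat\BB$ be the compact set $\{v_1\in\ov{\hat Y_1},\ v_2\in\ov{\hat Y_2}\}$. In this section constants depend only on $D$.

\subsection{The faces are foliated by disks}

Choose a point $a$ on $\bd g_j(\hat Y_j)$ and a point $b$ on the boundary of the landing domain of $T_2$ around it. Put $\xi_j=(g_j(v_j)-a)/(b-a)$. By (C2),
\begin{equation}\label{eq:xi}
|\xi_j|\le1/2\ \text{ if }v_j\in\ov{\hat Y_j},\qquad|\xi_j|\ge2\ \text{ if }v_j\in\bd Z_j.
\end{equation}
So on $\BB(Z_1,Z_2)$ the map $(\xi_1,\xi_2)$ is proper over the bidisk of radius $2$, and it has a zero. Since $g_j^{-1}(a)\subset K(V)$, this zero is a corner.

Now let $z_j$ range over the connected set $K(V)\cap\ov{Z_j}$. The set of pairs for which $P(z_1,z_2)$ exists is open by Lemma \ref{lem:corner}, closed by Lemma \ref{lem:para}, and non-empty. Hence all these corners exist.

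\begin{lemma}\label{lem:disk}
Let $z_1\in K(V)\cap\ov{Z_1}$ and let $Y\subset Z_2$ be a $V$-piece. Then the leaf
$$\Sigma(z_1,Y)=\{P\in\PP(V):v_1=z_1,\ v_2\in Y\}$$
is a smooth disk. The same holds with the indices exchanged.
\end{lemma}

\begin{proof}
The leaf $\Sigma$ is a relatively compact analytic curve, and its boundary is the Jordan curve $\{P(z_1,z):z\in\bd Y\}$. Near this boundary the curve $\{v_1=z_1\}$ is smooth. After a local extension of the motion, $P\mapsto h_P^{-1}(v_2)$ is quasiregular there. It is injective over $K(V)$, hence a local homeomorphism at points of $\bd\Sigma$. So $\Sigma$ lies on one side of its boundary, which is positively oriented by $\bd Y$. Since $\C^2$ contains no compact curve, $\Sigma$ is irreducible.

The Hamiltonian vector field of $v_1-z_1$ is tangent to the level curves of this function and has no zeros on the smooth ones. By the Poincar\'e--Hopf theorem, the turning number of $\bd\Sigma$ relative to this field is $1-2g$, where $g$ is the genus of a nearby smooth level. This $g$ is the arithmetic genus of $\Sigma$, which vanishes only if $\Sigma$ is a smooth disk. It remains to show that the turning number is $1$.

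At the point $P(z_1,z)$ use $v_2-z$ as a local coordinate. In this coordinate the vector field equals, up to sign, the determinant of Lemma \ref{lem:corner}, whose winding number is $0$. The secant to a nearby boundary point $P'=P(z_1,z')$ equals $z'(P')-z(P')$. Let $z$ and $z'$ go around $\bd Y$ together. The winding number of the secant is the sum of two terms. The first is computed with $P'$ frozen, and equals $1$ because $\bd Y$ is a Jordan curve. The second is computed with the labels $z,z'$ frozen, and equals $0$ because $z'-z$ is holomorphic and non-zero on $\ov\Sigma$.
\end{proof}

\begin{lemma}\label{lem:qs}
The set $\hat\BB$ is connected. Between any two of its points, the motion of $K(V)$ is quasisymmetric with a distortion function that depends only on $D$.
\end{lemma}

\begin{proof}
On the disk $\Sigma(z_1,Z_2)$ the function $\xi_2$ has at most $D$ zeros, by Lemma \ref{lem:corner}. By \eqref{eq:xi}, the disk $\Sigma(z_1,\hat Y_2)$ has modulus at least $\log4/(2\pi D)$ in $\Sigma(z_1,Z_2)$, hence bounded hyperbolic diameter. The same holds for the other family of leaves. So the torus $\{P(z_1,z_2):z_j\in\bd\hat Y_j\}$ has bounded Kobayashi diameter in $\PP(V)$.

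For distinct $x,y,z\in K(V)$, the ratio $s=(x-z)/(y-z)$ omits $0$ and $1$. By Schottky's theorem $|s(P)|\le\eta(|s(P')|)$ for $P,P'$ on the torus, where $\eta$ depends only on $D$ and $\eta(t)\to0$ as $t\to0$. Every boundary point of $\hat\BB$ lies on a closed leaf whose boundary is in the torus. Hence $\hat\BB$ is connected, and two applications of the maximum principle extend the inequality to all $P\in\hat\BB$.
\end{proof}

\subsection{The area theorem}

Let $a\ne b$ be points of $K(V)\cap Y_j$ such that $8|b-a|\le\dist(a,\bd Y_j)$ throughout $\hat\BB$. The moving curve $a+x(b-a)$, with $x\in[0,1]$ or with $|x|=1$, will be called an \emph{arc} in $Y_j$. A \emph{cycle} is a finite sum of closed loops made of arcs. An arc in $Y_1$ and an arc in $Y_2$ determine a chart $w$ of radius $4$ by Lemma \ref{lem:chart}. We call $\{|w_1|,|w_2|<2\}\subset\BB$ their \emph{corner set}.

\begin{theorem}[Area theorem]\label{thm:area}
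Let $\gamma_j$ be a cycle in $Y_j$ with at most $N$ arcs, and let $n_j(P)$ be its winding number around $v_j$. Let $\mathcal G$ be the union of the corner sets of all pairs of arcs of $\gamma_1$ and $\gamma_2$. Then
$$\Big|\int_\BB n_1n_2\;d\!\vol\Big|\le CN^4\vol(\mathcal G).$$
\end{theorem}

\begin{proof}
We first show that for an arc in $Y_1$ and $|x|\le1$, the curve $\{P\in\BB:w_1=x\}$ is a smooth disk. For $x=0$ this is Lemma \ref{lem:disk}. For each $z\in\bd Y_2$, apply Lemma \ref{lem:chart} in $\BB(\hat Y_1,\hat Y_2)$ with $a_2=z$ and $b_2$ close to $z$. It shows that the equations $w_1=x$, $v_2=z$ have a unique solution, and that it is transverse. So the curve has one boundary component, whose turning number is continuous in $x$ and therefore equals $1$. The proof of Lemma \ref{lem:disk} now applies. The same holds for arcs in $Y_2$.

By bilinearity we may assume that each $\gamma_j$ is a single loop, parametrized by $x_j\in\mathbb R/\mathbb Z$. Consider the piecewise smooth faces
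$$F_j=\{(x_j,P):P\in\BB,\ v_j=\gamma_j(x_j)\}.$$
Let $T$ be the torus that assigns to $(x_1,x_2)$ the unique solution of $v_j=\gamma_j(x_j)$, $j=1,2$. The function $n_1n_2$ has compact support in $\BB$. With suitable orientations we have identities of chains
$$\bd(n_1n_2\,\BB)=n_2F_1+n_1F_2,\qquad\bd(n_2F_1)=T=-\bd(n_1F_2).$$

Let $\beta=v_1\,dv_2$ and $\alpha=d\beta$, so that $d(\beta\wedge\bar\alpha)=\alpha\wedge\bar\alpha=4\,d\!\vol$. Each leaf $\{x_j=\text{const}\}$ of $F_j$ is a disk, so $\beta$ has a primitive on it. Normalize these primitives to vanish at the point of $T$ where the other parameter is $0$. They define a function $\phi_j$ on $F_j$. The forms $\beta-d\phi_j$ and $\bar\alpha$ vanish on the leaves, so on $F_j$ both are divisible by $dx_j$. Hence $\beta\wedge\bar\alpha=d(\phi_j\bar\alpha)$ on $F_j$. Two applications of Stokes' theorem give
$$4\int_\BB n_1n_2\;d\!\vol=\int_T(\phi_1-\phi_2)\,\bar\alpha.$$

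On $T$ write $\beta=\beta_1dx_1+\beta_2dx_2$ and $\alpha=A\,dx_1\wedge dx_2$. Then $\bd\phi_1/\bd x_2=\beta_2$ and $\bd\phi_2/\bd x_1=\beta_1$, so
$$A=\frac{\bd^2(\phi_1-\phi_2)}{\bd x_1\,\bd x_2}.$$
In particular $A$ has mean zero in each variable. We may therefore replace $\phi_1-\phi_2$ in the last integral by $\int_0^{x_1}\!\int_0^{x_2}A$, which differs from it by a sum of functions of one variable. So that integral is at most $(\int_T|\alpha|)^2$ in absolute value.

In the chart of a pair of arcs, $\alpha=f\,dw_1\wedge dw_2$ with $f$ holomorphic. The contribution of this pair to $\int_T|\alpha|$ is at most $C\sup_{|w_j|\le1}|f|$. By the mean value inequality this is at most $C\vol(\mathcal G)^{1/2}$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:control}}

Let $H_j\subset K(V)$ be the set of points of $Y_j$ that lie in no piece of level $5$. Every landing domain $U\subset Y_j$ has definite modulus in a piece of level $5$, so
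\begin{equation}\label{eq:H}
\diam U\le C\dist(U,H_j)\qquad\text{throughout }\PP(V).
\end{equation}
We will surround every part of $Y_j$ by a cycle that runs close to $H_j$. Fix $P_*\in\BB$ and small constants $\eps'\ll\eps$, depending only on $D$.

\smallskip\emph{Construction of the cycles.} At $P_*$ cover $Y_j$ by disks $D(x,\rho/10)$, with $\rho=\dist(x,\bd Y_j)$, as in the proof of Lemma \ref{lem:transfer}. For each of them let $F$ be the union of the disk and the pieces of level $5$ that meet it. Then $\bd F\subset H_j$. Moreover $F$ has bounded hyperbolic diameter in $Y_j$, so its diameter and its distance to $\bd Y_j$ are comparable to $\rho$. The set $F$ is a union of landing domains and points of $K(V)$, so it moves with $P$.

Take a square grid of mesh $\eps'\rho$ and the oriented boundary of the union of the squares that meet $\ov F$. Move each vertex of this boundary to a nearest point of $\bd F$. This gives a polygonal cycle with a bounded number $N_0$ of edges. For each vertex $a$ choose $b\in K(V)$ with $|b-a|=\eps\rho$, and add $N_0+1$ copies of the positively oriented circle with center $a$ through $b$. Call the result $\gamma_F$. By Lemma \ref{lem:qs} its edges and circles are arcs, if $\eps$ is small.

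We claim that for every $P\in\BB$ the winding number of $\gamma_F$ is non-negative on $Y_j$ and at least $1$ on $F$. Inside any of the circles it is at least $1$. Let $v\in Y_j$ lie outside all the circles. Put $z=v$ if $v\in K(V)$, and otherwise take $z$ on the boundary of the landing domain $U\ni v$. By \eqref{eq:H}, in the second case $\ov U$ stays at distance at least $c|b-a|$ from each vertex $a$. The edges at $a$ are much shorter than this, so the polygon winds equally around $v$ and $z$. By Lemma \ref{lem:qs}, $z$ stays away from the polygon over the connected set $\hat\BB$. So the winding number can be computed at $P_*$, with the grid cycle in place of the polygon. It is $0$ or $1$, and it is $1$ if $v\in F$. This proves the claim.

\smallskip\emph{Summation.} For sets $F_1\subset Y_1$ and $F_2\subset Y_2$ of this kind, Theorem \ref{thm:area} now gives
$$\vol\{P\in\BB:v_1\in F_1,\ v_2\in F_2\}\le C\vol(\mathcal G(F_1,F_2)),$$
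where $\mathcal G(F_1,F_2)$ is the union of the corner sets of $\gamma_{F_1}$ and $\gamma_{F_2}$. The sets on the left cover $\BB$. On a corner set each $v_j$ is hyperbolically close to a vertex, so by Lemma \ref{lem:qs} the sets on the right have bounded overlap. Their union $\mathcal G$ therefore satisfies $\vol(\mathcal G)\ge c\vol(\BB)$.

Suppose $P\in\mathcal G$ and $v_j$ lies in a landing domain $U_j$. By \eqref{eq:H} and Lemma \ref{lem:qs}, the ratio $\diam U_j/\dist(U_j,\bd Y_j)$ is as small as we wish throughout $\BB$, provided $\eps$ is small. Choose $\eps$ so that $\Mod(Y_j,U_j)\ge2m_*$. If both critical values lie in landing domains, then $V'$ is $m_*$-wide by \eqref{eq:mod} and \eqref{eq:wide}.

Thus $\mathcal G$ is covered by disjoint $m_*$-wide parapuzzle pieces contained in $\BB$, together with parameters that have a critical value in $K(V)$. Theorem \ref{thm:wide} and \eqref{eq:esc} give $\vol(\BB\sm\CC)\ge\frac12\vol(\mathcal G)$. \qed

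\section{A priori bounds throughout a parapuzzle piece}\label{sec:bounds}

Let $P$ be admissible and interlocked. For a small piece $I\ni\om_1$, let $V(I)$ be the union of $I$ and its landing domain that contains $\om_2$. This is a nice set, and we write $\PP(I)=\PP(V(I))$. The first landing map to $I$ has degree at most $2$ on each landing domain. Let $r(I)$ be the least $r\ge1$ with $P^r(I)\cap I\ne\emptyset$.

The following construction adapts the favorite child of \cite{AKLS} to two critical points.

\begin{lemma}\label{lem:child}
There are a piece $I'\ni\om_1$ and an iterate $P^p:I'\to I$ of degree at most $8$ such that $r(I')\ge p\ge2r(I)$.
\end{lemma}

\begin{proof}
Let $f:I^*\to I$ be the branch of the first return map at $\om_1$. Suppose the $f$-orbit of $\om_1$ stays in $I^*$. Since $\om_1$ accumulates on $\om_2$, the same is then true of every critical point of $f$, and $f$ is a renormalization. So there is a least $m\ge1$ with $f^m(\om_1)\notin I^*$. Let $R$ be the return domain containing $f^m(\om_1)$, and let $I'$ be the component of $f^{-m}(R)$ containing $\om_1$. It maps onto $I$ after $m+1\ge2$ returns, which take time $p$.

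The points of $f^i(I')$, $0\le i\le m$, leave $I^*$ after exactly $m-i$ steps. So these pieces are disjoint, and $r(I')\ge p$. Only the first of them contains $\om_1$, and at most one contains the first landing point of $\om_2$. Hence the orbit of $I'$ covers $\om_2$ at most once during the first $m$ returns, and at most once during the last.
\end{proof}

Starting from a small piece $I_0$, put $I_{l+1}=I_l'$, with transition time $p_l$. Then
\begin{equation}\label{eq:times}
r(I_{l+1})\ge p_l\ge2p_{l-1}>p_{l-1}+\dots+p_0.
\end{equation}
A return domain of $I_{l+1}$ with return time $r$ maps onto $I_l$ at time $r+p_l$. By \eqref{eq:times} we get, for $i\le l$:
\begin{equation}\label{eq:into}
\begin{array}{c}\text{the transition map $I_{l+1}\to I_i$ sends each return domain of $I_{l+1}$}\\ \text{into a landing domain of $I_l$.}\end{array}
\end{equation}
For $l<n$ these relations persist throughout $\PP(I_n)$.

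Let $\delta_l$ be the infimum of $\Mod(I_l,R)$ over all return domains $R$ of $I_l$, regarded as a function on $\PP(I_n)$. Every pull-back of $I_l$ strictly inside $I_l$ lies in a return domain. So $\delta_{l+1}\ge\delta_l/8$, and
\begin{equation}\label{eq:collar}
\Mod(B',B)\ge\delta_l/2
\end{equation}
whenever $B\subset B'$ are landing domains of $I_{l+1}$ and $I_l$.

We also have $\delta_0>0$. Indeed, the return domains are compactly contained in $I_0$, their diameters tend to $0$, and near the vertices the picture is self-similar. By quasiconformality of the motion, $\delta_0$ is bounded below near $P$.

\begin{covering}[\cite{KL}]
Let $A\Subset A'\Subset X$ and $B\Subset B'\Subset Y$ be Jordan domains. Let $g:X\to Y$ be proper of degree at most $D$, mapping $A'$ properly onto $B'$ with degree at most $d$, and $A$ properly onto $B$. Suppose $\Mod(B',B)>\eta\Mod(X,A)$, where $0<\eta\le1$. Then either $\Mod(X,A)\ge\eps(\eta,D)>0$, or
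$$\Mod(Y,B)<C\eta^{-1}d^2\Mod(X,A)$$
with an absolute constant $C$.
\end{covering}

\begin{lemma}\label{lem:bounds}
There is $\delta>0$ such that, for all large $n$ and all $l\le n$, we have $\delta_l\ge\delta$ throughout $\PP(I_n)$.
\end{lemma}

\begin{proof}
Fix a parameter in $\PP(I_n)$ and a large absolute constant $M$. Let $M\le l\le n-2$ and $\nu=\min_{i\le l}\delta_i$. Let $g:I_l\to I_{l-M}$ be the transition map, and let $R$ be a return domain of $I_{l+2}$. By \eqref{eq:into}, the image of $R$ in $I_{l-M}$ lies in landing domains $B\subset B'$ of $I_{l+1}$ and $I_l$. Let $A\subset A'$ be the components of their $g$-preimages that contain the image of $R$ in $I_l$. By \eqref{eq:collar},
$$\Mod(B',B)\ge\nu/2,\qquad\Mod(I_{l-M},B)\ge M\nu/2.$$

Each piece in the orbit from $A'$ to $B'$ is a pull-back of $I_l$. If it contains a critical point, it lies in $V(I_l)$. Two visits to the same component of $V(I_l)$ are at least $r(I_l)$ apart, while $g$ takes time less than $2r(I_l)$ by \eqref{eq:times}. So $g:A'\to B'$ has degree at most $16$.

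Suppose $\Mod(I_l,A)<64\nu$. Then the Covering Lemma applies with $\eta=1/128$, $d=16$ and $D=8^M$. Its second alternative fails when $M$ is large, so $\Mod(I_l,A)\ge\eps$. In either case \eqref{eq:mod} gives
$$\delta_{l+2}\ge\min(\nu,\eps/64).$$
The numbers $\delta_0,\dots,\delta_{M+1}$ are bounded below near $P$, and $\PP(I_n)$ shrinks to $P$. The lemma follows by induction on $l$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
We prove the statement with $\PP_n=\PP(I_n)$ for every admissible interlocked $P\in\UU$. This includes $P_0$ if it is interlocked and $V_0$ is small.

Choose $N$ with $N\delta/2\ge m_0$. For large $n$ put $T_i=I_{n-1-(12-i)N}$, $0\le i\le12$. By \eqref{eq:collar} and Lemma \ref{lem:bounds}, these pieces satisfy (C2) throughout $\PP(I_n)$. The transition map $g:I_n\to T_0$ has degree at most $D=8^{12N+1}$. By \eqref{eq:into} it sends the return domains of $I_n$ into landing domains of $T_{12}$.

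Write $g=\tilde g\circ P$, and consider the components in $P(I_n)$ of the $\tilde g$-preimages of the landing domains of $T_6$. They cover all landing domains of $I_n$ in $P(I_n)$, and they are disjoint $V(I_n)$-pieces. If $v_1$ lies in none of them, then $v_1\in K(V(I_n))$. Otherwise let $I^-\ni\om_1$ be the preimage of the one containing $v_1$, and let $V$ be obtained from $V(I_n)$ by replacing $I_n$ with $I^-$. By Lemma \ref{lem:para}(ii), the resulting parapuzzle pieces $\PP(V)$ partition the remaining part of $\PP(I_n)$.

Each such $V$ is $2D$-controlled.
\begin{itemize}
\item For $j=2$ use $T_0,\dots,T_6$, and let $g_2$ be the conformal landing map $Q^2\to I_n$ followed by $g$. A landing domain of $V$ in $I_n$ is either $I^-$ or part of a return domain of $I_n$. This gives (C1).
\item For $j=1$ use $T_6,\dots,T_{12}$, and let $g_1$ be $\tilde g$ followed by the first landing map to $T_6$. Every landing domain of $V$ lies in a landing domain of $I_n$. This gives (C1).
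\end{itemize}
The theorem now follows from Theorem \ref{thm:control}, \eqref{eq:esc} and Lemma \ref{lem:shrink}.
\end{proof}

\section{Proof of Theorem \ref{A}}\label{sec:A}

By Corollary \ref{cor:exp} we may discard those $P\in\YY$ with a critical point in $J$ that accumulates on no critical point. Each remaining map is either interlocked, or has a recurrent critical point in $J$, say $\om_1$, whose orbit stays at positive distance from $\om_2$.

Divide these maps into countably many classes, according to $k$, to this alternative, to an upper bound for the periods of renormalization and, in the second case, to a lower bound for that distance. Let $P_0$ belong to one class. If $V_0$ and $\UU$ are small, then every map of this class in $\UU$ is admissible, because return times to a component of $V_0$ exceed the bound on periods. In the second case we also arrange that the orbit of $\om_1$ avoids $V_0^2$. By the theorems of Lindel\"of and Fubini, it suffices to show that the class is null in $\UU$.

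\subsection{Interlocked maps}

The parapuzzle pieces $\PP(I)$ form a countable family. Any two of them are nested or disjoint, since at a common parameter the corresponding sets $V(I)$ are nested. Let $E\subset\CC$ be the set of admissible interlocked maps for which the proof of Theorem \ref{B} gives a constant at least $c$. Any open set $O\supset E$ contains a disjoint family of these pieces that covers $E$ and satisfies the estimate of Theorem \ref{B}. So $E$ has outer measure at most $(1-c)\vol(O)$, and $E$ is null.

\subsection{One recurrent critical point}

Now let $\om_1$ be recurrent and stay away from $\om_2$. A \emph{child} of a piece containing $\om_1$ is a pull-back of it of degree $2$ that contains $\om_1$. Each such piece has at least two children: its central return domain, and the piece constructed in Lemma \ref{lem:child}, which now has degree $2$. Fix a piece $X\ni\om_1$, with central return domain $X^*$. We choose pieces $I\Subset I^+$ and a family of pull-backs $Y\ni v_1$ of $I^+$ as follows.

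\smallskip\emph{Case 1: $X$ has infinitely many children.} Put $I^+=X$ and $I=X^*$. Following a child until the next visit of the critical orbit to $X^*$, we obtain infinitely many conformal maps $P^t:Y\to I^+$ with $v_1\in Y$ and $P^t(v_1)\in I$. We use these $Y$.

\smallskip\emph{Case 2: $X$ has a smallest child $I^+$.} Let $I\subset I^+$ be the preimage of $X^*$. It contains $\om_1$, since otherwise the pull-back of a non-central return domain would be a smaller child. Moreover, the critical orbit avoids $I^+\sm I$. Indeed, a point of the orbit there would lie in a piece that maps conformally onto $X$, and the first entry of the orbit into that piece would give a smaller child. We use all pull-backs $Y\ni v_1$ of $I^+$.

\smallskip
Let $d(Y)$ be the degree of $P^t:Y\to I^+$. In both cases
\begin{equation}\label{eq:div}
\sum_Y1/d(Y)=\infty.
\end{equation}
In Case 2 this is Yoccoz's observation that $I^+$ has at least $2^g$ descendants of degree $2^g$. In both cases, if $Y'\subsetneq Y$ belong to the family, then $P^t(Y')\subset I$.

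Next we reduce to one parameter. Choose a nice set $V$ with $V^1\subset I$ and $\PP(V)\Subset\UU$, so deep that there are fixed polygonal Jordan domains with
$$I\subset\Delta'\Subset\Delta\Subset I^+\qquad\text{throughout }\PP(V).$$
If $k=1$, let $S=\PP(V)$. If $k=2$, we take for $V^2$ the pull-back of $V_0$ at a large time $n$ at which $P^n(\om_2)$ is very close to a critical point, and for $V^1$ any deeper piece. We then let $S$ be the level curve through $P$ of the function $P^n(\om_2)$ in $\PP(V)$. On $S$ the point $v_2$ stays away from $\bd Q^2$. All these data come from a countable list, and almost every level curve is smooth. So we may fix the data and prove that the corresponding parameters have zero area in $S$.

For $Y\subsetneq Q^1$, let $\Omega(Y)$ be the component containing $P$ of $S\cap\PP(V_Y)$, where $V_Y$ is obtained from $V$ by replacing $V^1$ with the preimage of $Y$. By Lemma \ref{lem:para}, $\Omega(Y)\Subset S$. Let $N(Y)$ be the number of times $v_1$ winds around $Y$ along $\bd\Omega(Y)$. By the argument principle, the function $\Xi=P^t(v_1)$ maps $\Omega(Y)\cap\Xi^{-1}(\Delta)$ properly onto $\Delta$ with degree $N(Y)d(Y)$. These winding numbers are non-negative, and they add up over the components of a refinement. So they are bounded by a constant $N$.

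Consequently the extremal distance in $\Omega(Y)$ between $\Xi^{-1}(\Delta')$ and the boundary is at least
$$\lambda(Y)=\frac{\Mod(\Delta,\Delta')}{N\,d(Y)}.$$
The next set $\Omega(Y')$ lies in $\Xi^{-1}(\Delta')$. By \eqref{eq:div} the sets $\Omega(Y)$ shrink to $P$, so we may assume that they lie in a coordinate disk of $S$.

In Case 1, the component of $\Xi^{-1}(\Delta)$ containing $P$ is simply connected by the maximum principle, and it maps to $\Delta$ with degree at most $N$. Let $B\subset\Delta'$ be a disk that lies in the basin of $\infty$ for all nearby maps. By the distortion theorem for maps of bounded valence, the component of $\Xi^{-1}(\Delta')$ containing $P$ meets $\Xi^{-1}(B)$ in a set of area comparable to its squared diameter. At these parameters $\om_1$ escapes. So $P$ is not a density point, and the parameters of Case 1 have zero area.

In Case 2 we use McMullen's argument \cite[\S2.8]{Mc}. As $P$ varies, the sets $\Omega(Y)$ form a tree. By Carleman's isoperimetric inequality, the immediate successors of $\Omega(Y)$ have total area at most $e^{-4\pi\lambda(Y)}\area\Omega(Y)$. Weight each set by $\exp(4\pi\sum\lambda)$, the sum being taken over its ancestors. The weighted total area of the $n$-th level of the tree is then non-increasing in $n$. By \eqref{eq:div} the weights tend to $\infty$ at every parameter in question, so by Fatou's lemma these parameters have zero area. This completes the proof of Theorem \ref{A}. \qed

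\end{document}
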